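# A single-copy formula and second-order asymptotics for composite quantum hypothesis testing

Claude

*Autonomous unpublished manuscript*

## Abstract

We test $n$ copies of a quantum state against an unknown i.i.d. alternative from a compact set $\mathcal A$. The optimal Stein exponent has been known in general only as a regularised limit over $n$. We show that it equals the Umegaki relative entropy distance to a compact set $\mathcal A^\sharp$ of single-copy matrices, built from $\mathcal A$ by spectral factorisation. For positive definite alternatives we also determine the $\sqrt n$ term, which is a quantile of the minimum of a Gaussian process. The same construction solves a problem of Frenkel, Mosonyi, Vrana and Weiner, and gives single-copy Hoeffding and Chernoff exponents for convex hypotheses.

## 1. Introduction

### 1.1 The problem

Let $\mathcal N,\mathcal A$ be nonempty compact sets of states on $\mathbb C^d$. A test is an operator $0\le T\le I$. Define
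$$\beta_{n,\varepsilon}(\mathcal N\|\mathcal A)=\min_T\Big\{\max_{\sigma\in\mathcal A}\operatorname{tr}T\sigma^{\otimes n}:\ \operatorname{tr}T\rho^{\otimes n}\ge1-\varepsilon\ \ \forall\rho\in\mathcal N\Big\},$$
$$\operatorname{Stein}(\mathcal N\|\mathcal A)=\lim_{\varepsilon\to0}\liminf_{n\to\infty}-\tfrac1n\log\beta_{n,\varepsilon}(\mathcal N\|\mathcal A).$$
We use these definitions, and $D(\rho\|\omega)=\operatorname{tr}\rho(\log\rho-\log\omega)$, also for unnormalised alternatives. Classically the Stein exponent is $\min_{\rho,\sigma}D(\rho\|\sigma)$. The problem is to find its quantum replacement.

### 1.2 Best previous results

**First order.** For simple hypotheses the exponent is $D(\rho\|\sigma)$ [2]. For composite ones, Berta, Brandão and Hirche [3] and Lami [4] expressed it as a limit of $n$-copy relative entropies to mixtures $\int\sigma^{\otimes n}d\mu(\sigma)$. Fang, Cao, Cheng, Gao and Hayashi [6] proved the strong converse. The classical formula fails for convex $\mathcal A$ [3] and for two-element $\mathcal A$ [5]. There are single-copy bounds [5, 7, 11], a criterion for when regularisation is unnecessary [8], and approximation algorithms for convex families [9]. To my knowledge, no general single-copy formula was known.

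**Second order.** The $\sqrt n$ term is known for simple hypotheses [12, 13], for special alternatives with additive relative entropy [14], and in classical problems [1, 15]. Grinko and Lami [16] give finite-$n$ bounds in terms of an $n$-copy relative entropy. These do not identify the $\sqrt n$ term.

**Error exponents.** The general composite Hoeffding exponent is also known only in regularised form [10]. To obtain single-copy bounds, Frenkel, Mosonyi, Vrana and Weiner [7] asked for a description of
$$\mathcal C(\mathcal R)=\{C\ge0:\ \operatorname{tr}TC^{\otimes n}\le\sup_{\sigma\in\mathcal R}\operatorname{tr}T\sigma^{\otimes n}\text{ for all }n\text{ and all tests }T\}.$$
They solved the cases where $\mathcal R$ is commutative or has two elements.

### 1.3 New results

Integrals over the unit circle $\mathbb T$ use normalised arc length. A *weight* is a measurable function $W$ from $\mathbb T$ to the positive definite matrices, with $W$ and $W^{-1}$ bounded. By the Wiener–Masani theorem [17], $W=FF^*$ almost everywhere, where $F$ and $F^{-1}$ are bounded and holomorphic in the disc. The *mean* of $W$ is
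$$G(W)=F(0)F(0)^*.$$
For a compact set $\mathcal A$ of positive definite matrices and $t\in[0,1]$, put
$$\mathcal A_t=\operatorname{cl}\Big\{G\big(\sigma(\cdot)^{s(\cdot)}\big):\ \sigma:\mathbb T\to\mathcal A,\ s:\mathbb T\to[0,1]\text{ measurable},\ \int s=t\Big\},$$
$$\mathcal A^\sharp_t=\{\tau^{1/t}:\tau\in\mathcal A_t\}\quad(t>0),\qquad \mathcal A^\sharp=\operatorname{cl}\bigcup_{0<t\le1}\mathcal A^\sharp_t .$$
If $\mathcal A$ contains singular matrices, let $\mathcal A^\sharp$ be the set of limits of sequences $\omega_j\in(\mathcal A+\delta_jI)^\sharp$ with $\delta_j\downarrow0$. In either case $\mathcal A^\sharp$ is a compact set of $d\times d$ matrices that contains $\mathcal A$ and does not depend on the null hypothesis.

**Theorem 1.** For all nonempty compact sets of states,
$$\operatorname{Stein}(\mathcal N\|\mathcal A)=\min_{\rho\in\mathcal N}\ \min_{\omega\in\mathcal A^\sharp}D(\rho\|\omega).$$

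**Theorem 2.** Let $\rho$ be any state and $\mathcal A$ a compact set of positive definite matrices. Let $D_*=\min_{\omega\in\mathcal A^\sharp}D(\rho\|\omega)$ and let $\mathcal M$ be the set of minimisers. Put $L_\omega=\log\rho-\log\omega-D_*$, with $\log\rho$ taken on its support.

(i) For $\omega,\omega'\in\mathcal M$ we have $\operatorname{tr}\rho[\log\omega,\log\omega']=0$. Equivalently, $\operatorname{tr}\rho L_\omega L_{\omega'}$ is real.

(ii) Let $(Z_\omega)_{\omega\in\mathcal M}$ be the continuous centred Gaussian process with covariance $\operatorname{tr}\rho L_\omega L_{\omega'}$, and let $Z=\min_\omega Z_\omega$. For $0<\varepsilon<1$,
$$-\log\beta_{n,\varepsilon}(\rho\|\mathcal A)=nD_*+\sqrt n\,q_\varepsilon+o(\sqrt n),\qquad q_\varepsilon=\max\{q:\Pr(Z\ge q)\ge1-\varepsilon\}.$$

**Theorem 3.** Let $\mathcal R$ be a compact set of positive semidefinite matrices, and let $C\ge0$. Then $C\in\mathcal C(\mathcal R)$ if and only if for every $\delta>0$ there is a measurable $\sigma:\mathbb T\to\mathcal R$ with $C\le G(\sigma+\delta I)$. If all elements of $\mathcal R$ are invertible, this says that $C\le\tau$ for some $\tau\in\mathcal R_1$.

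**Theorem 4.** Let $\mathcal N,\mathcal A$ be compact convex sets of positive definite states, and put
$$Q(t)=\max\{\operatorname{tr}\tau\tau':\tau\in\mathcal N_{1-t},\ \tau'\in\mathcal A_t\}.$$
There are tests with worst-case type I and type II errors at most $e^{-nR_0+o(n)}$ and $e^{-nR_1+o(n)}$ if and only if
$$\min_{0\le t\le1}\big[(1-t)R_0+tR_1+\log Q(t)\big]\le0 .$$
In particular, the Chernoff exponent is $-\min_t\log Q(t)$.

**Examples.**

1. If $\mathcal A$ is commutative, then $\log\mathcal A^\sharp$ is the convex hull of $\log\mathcal A$, and the classical formula holds for every $\rho$.
2. Let $\mathcal A=\{U_w\sigma U_w^*:w\in\mathbb T\}$ on a qubit, with $U_w=\operatorname{diag}(1,w)$ and $\sigma>0$ not diagonal. Write $\sigma=LL^*$ with $L$ lower triangular. The factor $F(w)=U_wLU_w^{-1}$ gives $\operatorname{diag}(\sigma_{11},\det\sigma/\sigma_{11})\in\mathcal A^\sharp$. For $\rho=\operatorname{diag}(1,0)$ this yields the exponent $-\log\sigma_{11}$, which the test $\rho^{\otimes n}$ attains. The classical formula gives the larger value $-(\log\sigma)_{11}$.
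3. In the setting of Theorem 2, suppose $\sigma_1,\sigma_2$ both minimise $D(\rho\|\cdot)$ on $\mathcal A$ and $\operatorname{tr}\rho[\log\sigma_1,\log\sigma_2]\ne0$. By part (i), the Stein exponent is strictly below $D(\rho\|\sigma_1)$.

**Scope.** The formulas contain no tensor powers and no limit in the blocklength. The set $\mathcal A^\sharp$ is generated by functions on a circle, and I do not claim a closed form for it. I do not treat second order for singular alternatives, or Theorem 4 for nonconvex sets.

### 1.4 Method

Our approach parallels the one that Zhou, Wei and Hero [1], following Gutman, use for classical outlier testing, and Theorem 2 is a quantum analogue of their second-order result. An error constraint for every member of a class is equivalent, up to polynomial factors, to a constraint on one envelope: the likelihood maximised over the class, type by type. Thresholding that envelope is optimal. Linearising the tied competitors then gives a minimum of jointly Gaussian variables.

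Here product vectors $x^{\otimes n}$ replace types. Amplitudes are holomorphic in $x$, so the score optimised over $\mathcal A$ must be replaced by its plurisubharmonic envelope. This is what produces $\mathcal A^\sharp$.

Steps 2 and 3 of Proposition 6 follow Berndtsson's positivity and comparison arguments [21], in the form Guan and Zhou derived from optimal extension [20]. Viewing $G$ as an interpolation of norms follows Coifman and Semmes [22]. Finski's work relating norms on section rings to Mabuchi geodesics suggested the approach. The Fock space limit is standard in quantum local asymptotic normality.

## 2. Preliminaries

An *analytic disc* in a domain is a map into it that is holomorphic near the closed unit disc. We use three results from complex analysis.

**(P1)** (Poletsky [18].) Let $f\ge0$ be continuous on a domain in $\mathbb C^k$. Then $x\mapsto\inf\int_{\mathbb T}f\circ p$, taken over analytic discs in the domain with $p(0)=x$, is plurisubharmonic.

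**(P2)** (Poletsky [18].) Let $\mathcal K$ be a compact subset of an open ball in $\mathbb C^k$. Suppose $|P(x)|\le\max_{\mathcal K}|P|$ for all polynomials $P$. Then for every open $U\supset\mathcal K$ and $\eta>0$ there is an analytic disc $p$ in the ball with $p(0)=x$, such that $p(w)\in U$ outside a subset of $\mathbb T$ of measure at most $\eta$.

**(OT)** (Optimal Ohsawa–Takegoshi extension [19, 20].) Let $\Delta\subset\mathbb C$ be a disc with centre $z_0$ and let $\varphi$ be plurisubharmonic on $\Delta\times\mathbb C^N$. Every entire $P_0$ has a holomorphic extension $P$, with $P(z_0,\cdot)=P_0$, such that
$$\frac1{|\Delta|}\int_{\Delta\times\mathbb C^N}|P|^2e^{-\varphi}\le\int_{\mathbb C^N}|P_0|^2e^{-\varphi(z_0,\cdot)}.$$

Inner products are antilinear in the first variable. We use freely that $\log x$ and $x^s$ with $0\le s\le1$ are operator monotone.

**Lemma 5.** Let $W$ be a weight.

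(a) $\langle x,G(W)^{-1}x\rangle=\inf\int\langle p,W^{-1}p\rangle$, over analytic discs with $p(0)=x$. Hence $G$ is well defined and monotone.

(b) $G(W\otimes W')=G(W)\otimes G(W')$.

(c) For bounded real $s$ and a constant matrix $S>0$, we have $G(e^sW)=e^{\int s}G(W)$ and $G(S^s)=S^{\int s}$.

*Proof.* (a) By subharmonicity, $\int|F^{-1}p|^2\ge|F(0)^{-1}x|^2$. The Taylor polynomials of $F(w)F(0)^{-1}x$ approach equality.

(b) Tensor the factors.

(c) Let $\zeta$ be holomorphic, with real part the Poisson integral of $s$. Use the factors $e^{\zeta/2}F$ and $S^{\zeta/2}$. ∎

Through Section 4, $\mathcal A$ is compact and $e^{-b}I\le\sigma\le e^bI$ for $\sigma\in\mathcal A$. By Lemma 5, elements of $\mathcal A_t$ lie between $e^{-bt}I$ and $e^{bt}I$. So $\|\log\omega\|\le b$ on $\mathcal A^\sharp$. Lemma 5 also gives
$$G(\sigma^s)\le G((\sigma+\delta I)^s)\le(1+e^b\delta)^{\int s}\,G(\sigma^s).\tag{1}$$
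Taking logarithms shows that the two definitions of $\mathcal A^\sharp$ agree for such $\mathcal A$.

**The envelope.** Let $\mathcal B$ be a compact set of matrices between $e^{-b}I$ and $e^bI$. Choose a net in $\mathcal B$ of size $O(n^{d^2})$ such that every $\sigma\in\mathcal B$ satisfies $\sigma\le(1+1/n)\sigma'$ for some net point $\sigma'$. Put $S_n(\mathcal B)=e\sum_{\sigma'}\sigma'^{\otimes n}$. Write $p_n=cn^{d^2}$, with $c=c(d,b)$ sufficiently large. Then for $\sigma\in\mathcal B$ and $T\ge0$,
$$\sigma^{\otimes n}\le S_n(\mathcal B),\qquad \operatorname{tr}TS_n(\mathcal B)\le p_n\max_{\sigma\in\mathcal B}\operatorname{tr}T\sigma^{\otimes n}.\tag{2}$$
Write $S_n=S_n(\mathcal A)$.

## 3. Fractional powers of the envelope

Let $V=\mathbb C^d\otimes\mathbb C^r$, with $r\le d$ and $N=dr$. Matrices on $\mathbb C^d$ act on the first factor. For continuous $f:V\to[0,\infty)$, positive away from $0$ and with $f(\lambda x)=|\lambda|^2f(x)$, define an operator on $\operatorname{Sym}^nV$ by
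$$M_n[f]=\frac1{\pi^Nn!}\int_Ve^{-f(x)}\,|x\rangle\langle x|^{\otimes n}\,dx .$$
It is decreasing in $f$, and $M_n[\min_jf_j]\le\sum_jM_n[f_j]$. Schur's lemma and a trace computation give $M_n[|x|^2]=I$. Changing variables gives, for invertible $B$ and $Y>0$,
$$B^{\otimes n}M_n[f]B^{*\otimes n}=|\det B|^{-2}M_n[f\circ B^{-1}],\qquad M_n[\langle x,Y^{-1}x\rangle]=(\det Y)\,Y^{\otimes n}.\tag{3}$$
Put
$$f_t(x)=\min_{\sigma\in\mathcal A}\langle x,\sigma^{-t}x\rangle,\qquad\varphi_t(x)=\min_{\tau\in\mathcal A_t}\langle x,\tau^{-1}x\rangle\le f_t(x).$$

**Proposition 6.** For $n\ge1$, $t\in[0,1]$ and $\tau\in\mathcal A_t$,
$$\tau^{\otimes n}\le S_n^{\,t}\le p_n^2\,S_n(\mathcal A_t).\tag{4}$$
Moreover, on $\operatorname{Sym}^nV$,
$$S_n^{\,t}\le p_n^{\,t}\,M_n[\varphi_t].\tag{5}$$

*Proof.* We have $(\sigma^s)^{\otimes n}\le S_n^{\,s}$ pointwise on $\mathbb T$. Lemma 5 then gives the first inequality in (4).

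Put $M=M_n[f_1]$ and $M_t=M_n[\varphi_t]$. By (3), $M\ge e^{-bN}\sigma^{\otimes n}$ for all $\sigma\in\mathcal A$, so $S_n\le p_nM$. Thus (5) follows from $M^t\le M_t$. This is clear for $t=0,1$. We prove it for $0<t<1$, working on the strip $\Sigma=\{0<\operatorname{Re}z<1\}$.

*Step 1: $\varphi(z,x)=\varphi_{\operatorname{Re}z}(x)$ is plurisubharmonic on $\Sigma\times V$.* We show that $\varphi$ is the envelope (P1) of $f_{\operatorname{Re}z}(x)$.

Let $(\zeta,p)$ be an analytic disc centred at $(z,x)$, and put $s=\operatorname{Re}\zeta$. Then $\int s=\operatorname{Re}z$. Choose a measurable $\sigma(w)$ attaining the minimum in $f_{s(w)}(p(w))$. Lemma 5(a) gives
$$\int f_s(p)\ge\langle x,G(\sigma^s)^{-1}x\rangle\ge\varphi(z,x).$$

Conversely, fix $\sigma,s$ with $\int s=\operatorname{Re}z$, and a disc $p$ centred at $x$. The Fejér means $s_j$ of $s$ are trigonometric polynomials with values in $(0,1)$. They have the same mean as $s$ and converge to $s$ almost everywhere. So $s_j=\operatorname{Re}\zeta_j$ for polynomial discs $\zeta_j$ in $\Sigma$ centred at $z$, and
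$$\int f_{s_j}(p)\le\int\langle p,\sigma^{-s_j}p\rangle\longrightarrow\int\langle p,\sigma^{-s}p\rangle .$$
Taking the infimum over $p,\sigma,s$ proves the claim.

It follows that $\varphi_t(x)$ is convex in $t$. Hence $M_t$ is continuous on $(0,1)$.

*Step 2: for holomorphic $\xi:\Sigma\to\operatorname{Sym}^nV$, the function $g(z)=\langle\xi(z),M_{\operatorname{Re}z}^{-1}\xi(z)\rangle$ is subharmonic.* Take a disc $\Delta\Subset\Sigma$ centred at $z_0$, and put $u_0=M_{\operatorname{Re}z_0}^{-1}\xi(z_0)$. Apply (OT) to $P_0(x)=\langle u_0,x^{\otimes n}\rangle$.

The weight is invariant under $x\mapsto e^{i\theta}x$. So keeping only the part of the extension that has degree $n$ in $x$ does not increase its norm. That part has the form $\langle u(z),x^{\otimes n}\rangle$, with $u$ antiholomorphic, $u(z_0)=u_0$, and
$$\operatorname{avg}_\Delta\langle u,M_{\operatorname{Re}z}u\rangle\le\langle u_0,M_{\operatorname{Re}z_0}u_0\rangle=g(z_0).$$
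The mean value property and Cauchy–Schwarz give
$$g(z_0)=\operatorname{avg}_\Delta\langle u,\xi\rangle\le g(z_0)^{1/2}(\operatorname{avg}_\Delta g)^{1/2}.$$
This is the sub-mean value inequality for the continuous function $g$.

*Step 3: the maximum principle.* Take $\xi(z)=M^{z/2}\xi_0$. Then
$$g(z)\le\langle\xi(z),M_n[f_{\operatorname{Re}z}]^{-1}\xi(z)\rangle.$$
The right side is bounded and continuous on $\overline\Sigma$, and equals $|\xi_0|^2$ on both boundary lines. By Phragmén–Lindelöf, $g\le|\xi_0|^2$. Thus $M^{t/2}M_t^{-1}M^{t/2}\le I$, that is, $M^t\le M_t$. This proves (5).

*Step 4: the upper bound in (4).* With $\tau'$ ranging over the net of $\mathcal A_t$, we have $\varphi_t\ge(1+1/n)^{-1}\min_{\tau'}\langle x,\tau'^{-1}x\rangle$. By (3), $M_t\le2^Ne^{bN}S_n(\mathcal A_t)$. So the upper bound holds on $\operatorname{Sym}^nV$.

Take $r=d$. Then $\operatorname{Sym}^nV$ is the space of permutation-invariant operators on $(\mathbb C^d)^{\otimes n}$, on which both sides act by left multiplication. Testing the inequality on the negative spectral projection of $p_n^2S_n(\mathcal A_t)-S_n^t$ shows that this projection is zero. ∎

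Taking logarithms in (4), and then limits, gives
$$\log\omega^{\otimes n}\le\log S_n\qquad(\omega\in\mathcal A^\sharp).\tag{6}$$

**Remark.** The value $D_*$ can be approximated with certified error. Jensen's inequality, (4), (2) and Hoeffding's lemma give
$$t\operatorname{tr}\rho^{\otimes n}\log S_n\le3\log p_n+n\Big(t\max_{\omega\in\mathcal A^\sharp}\operatorname{tr}\rho\log\omega+\tfrac12t^2b^2\Big).$$
If $n\ge\log p_n$, take $t=\sqrt{(\log p_n)/n}$ and use (6) to get
$$0\le D_*-\tfrac1nD(\rho^{\otimes n}\|S_n)\le(3+b^2/2)\sqrt{(\log p_n)/n}.$$

## 4. Proof of Theorem 2

### 4.1 Reduction to a limit law

Write spectral decompositions $\rho^{\otimes n}=\sum_i\lambda_i|x_i\rangle\langle x_i|$, with $\lambda_i>0$, and $S_n=\sum_j\mu_j|y_j\rangle\langle y_j|$. Let $\ell_n$ take the value $\log(\lambda_i/\mu_j)$ with probability $\lambda_i|\langle x_i,y_j\rangle|^2$. The next lemma is essentially due to Li [12].

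**Lemma 7.** Let $c\in\mathbb R$.

(a) Some test satisfies $\operatorname{tr}T\rho^{\otimes n}\ge\Pr(\ell_n\ge c)$ and $\operatorname{tr}TS_n\le e^{-c}$.

(b) For every test, $\theta=\operatorname{tr}T\rho^{\otimes n}$ satisfies $\theta\le(\theta\Pr(\ell_n\ge c))^{1/2}+(e^c\operatorname{tr}TS_n)^{1/2}$.

*Proof.* (a) Put $\Pi_i=\mathbf 1\{S_n\le e^{-c}\lambda_i\}$, and let $T$ project onto the span of the vectors $\Pi_ix_i$. Then $\langle x_i,Tx_i\rangle\ge|\Pi_ix_i|^2$, which gives the first bound. Apply Gram–Schmidt in increasing order of $\lambda_i$. The vector added at step $i$ lies in the range of $\Pi_i$, so $\operatorname{tr}TS_n\le\sum_ie^{-c}\lambda_i$.

(b) Write $\theta=\sum_{i,j}\lambda_i\langle x_i,y_j\rangle\langle y_j,Tx_i\rangle$. Split the sum according to whether $\lambda_i\ge e^c\mu_j$. Apply Cauchy–Schwarz to each part and use $T^2\le T$. ∎

We will prove part (i) of the theorem, together with convergence in distribution:
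$$(\ell_n-nD_*)/\sqrt n\ \Longrightarrow\ Z.\tag{7}$$

This implies part (ii). Indeed, $Z$ is a continuous function of a finite-dimensional Gaussian vector, so its support is an interval. Hence $\Pr(Z>q)>1-\varepsilon$ for $q<q_\varepsilon$, and $\Pr(Z\ge q)<1-\varepsilon$ for $q>q_\varepsilon$. Take $c=nD_*+q\sqrt n$ and $n$ large. In the first case, Lemma 7(a) and (2) give $\beta_{n,\varepsilon}\le e^{-c}$. In the second, Lemma 7(b) and (2) give $\beta_{n,\varepsilon}\ge c'e^{-c}/p_n$ for a constant $c'>0$.

### 4.2 Purification

Let $r=\operatorname{rank}\rho$ and let $\psi\in V$ purify $\rho$, with second marginal $\rho_R>0$. For $\omega\in\mathcal A^\sharp$ put
$$X_\omega=I\otimes\log\rho_R-\log\omega\otimes I-D_*,$$
$$\delta_\omega=\langle\psi,X_\omega\psi\rangle=D(\rho\|\omega)-D_*\ge0,\qquad v_\omega=X_\omega\psi-\delta_\omega\psi\in\psi^\perp.$$
The $X_\omega$ are uniformly bounded. The set $\mathcal V=\{v_\omega:\omega\in\mathcal M\}$ is compact, and $\langle v_\omega,v_{\omega'}\rangle=\operatorname{tr}\rho L_\omega L_{\omega'}$ on $\mathcal M$.

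The left side of (7) has the spectral distribution, in the vector $\psi^{\otimes n}$, of
$$Z_n=n^{-1/2}\big(I\otimes\log\rho_R^{\otimes n}-\log S_n\otimes I-nD_*\big).$$

From now on $t=K/\sqrt n$, where $K>0$ is fixed as $n\to\infty$. Conjugate (4) and (5) by $B^{\otimes n}$, with $B=e^{tD_*/2}I\otimes\rho_R^{-t/2}$. Since $p_n^t\to1$ and $\det B\to1$, we obtain on $\operatorname{Sym}^nV$
$$(e^{-tX_\omega})^{\otimes n}\le e^{-KZ_n}\qquad(\omega\in\mathcal A_t^\sharp),\tag{8}$$
$$e^{-KZ_n}\le(1+o(1))M_n[\chi_t],\qquad\chi_t(x)=\min_{\omega\in\mathcal A_t^\sharp}\langle x,e^{tX_\omega}x\rangle.\tag{9}$$

### 4.3 The Fock space limit

Let $\mathcal F$ be the bosonic Fock space over $\psi^\perp\cong\mathbb C^k$, where $k=N-1$. Its exponential vectors $e_a$ satisfy $\langle e_a,e_{a'}\rangle=e^{\langle a,a'\rangle}$. They are linearly independent and span a dense subspace $\mathcal D$. The vacuum is $\Omega=e_0$. The self-adjoint field operators $\Phi(v)$ satisfy
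$$e^{z\Phi(v)}e_a=e^{z\langle v,a\rangle+z^2|v|^2/2}\,e_{a+zv}\qquad(z\in\mathbb C).$$
They obey the Weyl relations, with $[\Phi(v),\Phi(v')]=2i\operatorname{Im}\langle v,v'\rangle$.

We will use the following approximation fact.

**(A)** For finitely many commuting fields, trigonometric polynomials in those fields preserve $\mathcal D$. Such polynomials are dense in $L^2$ of every finite measure, and the joint spectral measure of any $u\in\mathcal D$ has all exponential moments. So a bounded Borel function of the fields, applied to $u$, can be approximated from $\mathcal D$ in $L^2$ with any fixed exponential weight.

Define $J_n:\mathcal D\to\operatorname{Sym}^nV$ linearly by $J_ne_a=(\psi+a/\sqrt n)^{\otimes n}$. Then $J_n\Omega=\psi^{\otimes n}$ and $\|J_nu\|\to\|u\|$. Expanding on pairs of exponential vectors gives two further limits. For $\omega\in\mathcal M$, with $X_\omega^{(i)}$ acting on copy $i$,
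$$\Big\langle J_nu,\,n^{-1/2}\sum_{i=1}^nX_\omega^{(i)}J_nu\Big\rangle\to\langle u,\Phi(v_\omega)u\rangle.\tag{10}$$
If $v_{\omega_n}\to v$ and $\sqrt n\,\delta_{\omega_n}\to0$, then
$$\langle J_nu,(e^{tX_{\omega_n}})^{\otimes n}J_nu\rangle\to\langle u,e^{K\Phi(v)}u\rangle.\tag{11}$$
For (11), the single-copy matrix element between $\psi+a/\sqrt n$ and $\psi+a'/\sqrt n$ is
$$1+n^{-1}\big(\langle a,a'\rangle+K\langle a,v\rangle+K\langle v,a'\rangle+K^2|v|^2/2+o(1)\big).$$

For $u\in\mathcal D$ and $v,y\in\psi^\perp$ put
$$d\nu_u(y)=\pi^{-k}|\langle u,e_y\rangle|^2e^{-|y|^2}dy,\qquad h_v(y)=e^{-2\operatorname{Re}\langle v,y\rangle-|v|^2/2}.$$
A Gaussian integral gives
$$\int h_v\,d\nu_u=\langle u,e^{-\Phi(v)}u\rangle.\tag{12}$$

**Lemma 8.** For $u\in\mathcal D$,
$$\limsup_n\langle J_nu,e^{-KZ_n}J_nu\rangle\le\int\sup_{v\in\mathcal V}h_{Kv}\,d\nu_u.\tag{13}$$
Suppose further that, along a subsequence, every $\omega\in\mathcal A^\sharp_t$ with $|v_\omega-v_0|<\gamma$ has $K\sqrt n\,\delta_\omega\ge\gamma$. Then along that subsequence $h_{Kv}$ may be replaced by $c(v)h_{Kv}$, where $c(v)=e^{-\gamma}$ for $|v-v_0|<\gamma$ and $c(v)=1$ otherwise.

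*Proof.* Put $x_y=\sqrt{1-|y|^2/n}\,\psi+y/\sqrt n$. The uniform measure on the unit sphere of $V$ projects to the uniform measure on the unit ball of $\psi^\perp$. Polar coordinates therefore give
$$\langle J_nu,M_n[\chi_t]J_nu\rangle=\frac{(n+k)!}{n!\,n^k\pi^k}\int_{|y|<\sqrt n}|\langle J_nu,x_y^{\otimes n}\rangle|^2\,\chi_t(x_y)^{-n-N}\,dy.$$
The prefactor tends to $\pi^{-k}$. The first factor of the integrand tends to $|\langle u,e_y\rangle|^2e^{-|y|^2}$.

For fixed $y$, uniformly in $\omega$,
$$n\big(\langle x_y,e^{tX_\omega}x_y\rangle-1\big)=K\sqrt n\,\delta_\omega+\tfrac12K^2\delta_\omega^2-\log h_{Kv_\omega}(y)+O(n^{-1/2}).$$
Let $\omega_n$ attain $\chi_t(x_y)$. Along a subsequence where $\sqrt n\,\delta_{\omega_n}\to\infty$, the factor $\chi_t(x_y)^{-n-N}$ tends to zero. Along a subsequence where $\sqrt n\,\delta_{\omega_n}$ is bounded, all limit points of $\omega_n$ lie in $\mathcal M$. Hence
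$$\limsup_n\chi_t(x_y)^{-n-N}\le\sup_{v\in\mathcal V}h_{Kv}(y).$$
Under the additional hypothesis, the same argument supplies the factor $c(v)$.

It remains to dominate the integrand. First,
$$|\langle\psi+a/\sqrt n,x_y\rangle|^{2n}\le e^{-|y|^2+2|a||y|}.$$
Second, Jensen's inequality, $\delta_\omega\ge0$ and $|x_y-\psi|\le\sqrt{2/n}\,|y|$ give
$$\chi_t(x_y)\ge\min_\omega e^{t\langle x_y,X_\omega x_y\rangle}\ge e^{-CK|y|/n}.$$
So the integrand is at most $C'e^{-|y|^2+C'|y|}$, uniformly in $n$. The reverse Fatou lemma and (9) finish the proof. ∎

A point $v_0\in\mathcal V$ is *exposed* if it is the unique maximiser on $\mathcal V$ of $\operatorname{Re}\langle\cdot,a_0\rangle$ for some $a_0$. To use (8), we must approximate such points within $\mathcal A_t^\sharp$.

**Lemma 9.** If $v_0$ is exposed, there are $\omega_n\in\mathcal A^\sharp_{K/\sqrt n}$ with $v_{\omega_n}\to v_0$ and $\sqrt n\,\delta_{\omega_n}\to0$.

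*Proof.* Otherwise the additional hypothesis of Lemma 8 holds for some $\gamma>0$. Write $v_0=v_\omega$ with $\omega\in\mathcal M$. By (6), $Z_n\le n^{-1/2}\sum_iX_\omega^{(i)}$. Jensen's inequality, (10) and Lemma 8 give, for every unit vector $u\in\mathcal D$,
$$e^{-K\langle u,\Phi(v_0)u\rangle}\le\int\sup_{v\in\mathcal V}c(v)h_{Kv}\,d\nu_u.$$

Apply this to the Weyl translate of $u$ by $-Ra_0$, which is again in $\mathcal D$. Translation shifts $\nu_u$ by $-Ra_0$, and shifts the mean of $\Phi(v_0)$ by $-2R\operatorname{Re}\langle v_0,a_0\rangle$. After cancelling a common factor,
$$e^{-K\langle u,\Phi(v_0)u\rangle}\le\int\sup_{v\in\mathcal V}c(v)\,e^{-2KR\operatorname{Re}\langle v_0-v,a_0\rangle}h_{Kv}\,d\nu_u.$$
As $R\to\infty$, the integrand decreases to $e^{-\gamma}h_{Kv_0}$. By (12),
$$e^{-K\langle u,\Phi(v_0)u\rangle}\le e^{-\gamma}\langle u,e^{-K\Phi(v_0)}u\rangle.$$
By (A), this extends to the normalisation of $\mathbf 1\{|\Phi(v_0)|\le\eta\}\Omega$. Letting $\eta\to0$ gives $1\le e^{-\gamma}$, a contradiction. ∎

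### 4.4 The upper bound and part (i)

Fix $q$. Put $Y_n=\mathbf 1\{Z_n\ge q\}\psi^{\otimes n}$ and $\theta=\limsup\|Y_n\|^2$. Take limits along an ultrafilter realising this limsup, and define $Y\in\mathcal F$ by $\langle u,Y\rangle=\lim\langle J_nu,Y_n\rangle$ for $u\in\mathcal D$. Then
$$\langle\Omega,Y\rangle=\theta,\qquad\|Y\|^2\le\theta.$$

Let $v$ be exposed and take $\omega_n$ from Lemma 9. By (8),
$$\langle Y_n,(e^{-tX_{\omega_n}})^{\otimes n}Y_n\rangle\le e^{-Kq}.$$
Cauchy–Schwarz and (11) then give
$$|\langle u,Y\rangle|^2\le\langle u,e^{K(\Phi(v)-q)}u\rangle\qquad(u\in\mathcal D,\ K>0).$$
By (A), we may replace $u$ by $\mathbf 1\{\Phi(v)<q\}u$. Letting $K\to\infty$ yields
$$\mathbf 1\{\Phi(v)<q\}\,Y=0\quad\text{for every exposed }v.\tag{14}$$

Apply (13) with $u=\Omega$ and $K=1$. Markov's inequality shows that $\theta>0$, and so $Y\ne0$, when $q$ is sufficiently negative.

Suppose two exposed points have $\operatorname{Im}\langle v,v'\rangle\ne0$. By the Stone–von Neumann theorem, $\Phi(v)$ and $\Phi(v')$ are, up to multiplicity, position and a nonzero multiple of momentum on $L^2(\mathbb R)$. By (14), some nonzero $L^2$ function and its Fourier transform both vanish on half-lines. This is impossible, because a nonzero Hardy space function cannot vanish on a set of positive measure.

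By Straszewicz's theorem, $\mathcal V$ lies in the closed convex hull of its exposed points. So all inner products on the real span $E$ of $\mathcal V$ are real. This proves (i).

The fields $\Phi(v)$ with $v\in E$ therefore commute. Write $\Phi(v)=\langle v,\Gamma\rangle$, where $\Gamma$ is an $E$-valued observable. In the vacuum, $\Gamma$ is standard Gaussian. The operator $\widehat Z=\min_{v\in\mathcal V}\langle v,\Gamma\rangle$ thus has the law of $Z$ in $\Omega$.

Return to arbitrary $q$. Apply (14) to a countable dense set of exposed points to get $Y=\mathbf 1\{\widehat Z\ge q\}Y$. Hence $\theta=\langle\Omega,Y\rangle\le\Pr(Z\ge q)^{1/2}\theta^{1/2}$, that is,
$$\limsup_n\|Y_n\|^2\le\Pr(Z\ge q).\tag{15}$$

### 4.5 The lower bound

Let $m=\dim E$ and let $B_E$ be the unit ball of $E$. By Jensen's inequality, the average of $h_{\xi+\eta}$ over $\eta\in B_E$ is at least $e^{-1/2}h_\xi$. So
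$$\sup_{v\in\mathcal V}h_{Kv}\le C\int_{K\mathcal V+B_E}h_\xi\,d\xi.$$
For $\xi\in K\mathcal V+B_E$ we have $-\Phi(\xi)\le-K\widehat Z+|\Gamma|$, and these operators commute. By (12) and (13),
$$\limsup_n\langle J_nu,e^{-KZ_n}J_nu\rangle\le C(1+K)^m\langle u,e^{-K\widehat Z+|\Gamma|}u\rangle,$$
with $C$ independent of $K$ and $u$.

Next,
$$|\langle\psi^{\otimes n},J_nu\rangle|\le\|Y_n\|\|J_nu\|+\|\mathbf 1\{Z_n<q\}J_nu\|.$$
Bounding the last term by Markov's inequality gives
$$|\langle\Omega,u\rangle|\le\|u\|\liminf_n\|Y_n\|+\Big[C(1+K)^m\langle u,e^{K(q-\widehat Z)+|\Gamma|}u\rangle\Big]^{1/2}.$$
By (A), this extends to $u=\mathbf 1\{\widehat Z\ge q+\gamma\}\Omega$ for any $\gamma>0$. For that vector the bracket is $O((1+K)^me^{-K\gamma})$, and $\langle\Omega,u\rangle=\|u\|^2=\Pr(Z\ge q+\gamma)$. Let $K\to\infty$ and then $\gamma\to0$:
$$\liminf_n\|Y_n\|^2\ge\Pr(Z>q).$$
Together with (15), this proves (7), and hence Theorem 2. ∎

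## 5. Proof of Theorem 1

For $\delta>0$, let $D_\delta(\rho)=\min\{D(\rho\|\omega):\omega\in(\mathcal A+\delta I)^\sharp\}$. This is continuous in $\rho$. By Theorem 2 it is the exponent of $\rho$ against $\mathcal A+\delta I$ at every fixed $\varepsilon$. So it increases as $\delta\downarrow0$ to a limit $D_0(\rho)\le\operatorname{Stein}(\rho\|\mathcal A)$. The test $T=I$ shows that $D_0\ge0$.

**The exponent equals $D_0$.** Let $0<R<\operatorname{Stein}(\rho\|\mathcal A)$ and $0<\varepsilon<1/2$. For all large $k$, some $k$-copy test has
$$\operatorname{tr}T\rho^{\otimes k}>1-\varepsilon,\qquad\max_{\sigma\in\mathcal A}\operatorname{tr}T\sigma^{\otimes k}<e^{-kR}.$$
These strict inequalities persist for $\rho'$ near $\rho$, and for $\sigma+\delta I$ with $\delta$ small.

Apply $T$ to $m=\lfloor n/k\rfloor$ blocks, and accept if at least $(1-2\varepsilon)m$ blocks accept. The type I error tends to zero uniformly near $\rho$. The type II error against $\mathcal A+\delta I$ is at most
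$$2^m(1+d\delta)^ne^{-kR(1-2\varepsilon)m}.$$
Let $\delta\to0$, then $k\to\infty$, then $\varepsilon\to0$. We get $D_0(\rho)\ge R$, and hence $D_0(\rho)=\operatorname{Stein}(\rho\|\mathcal A)$.

**Composite null.** Let $0<R<\inf_{\rho\in\mathcal N}D_0(\rho)$. Finitely many of the neighbourhoods above cover $\mathcal N$. Tomography on $\lfloor\sqrt n\rfloor$ copies selects one that contains the true null state, with probability tending to one uniformly. Run its test on the remaining copies. The type II bound holds whichever neighbourhood is selected. Thus $\operatorname{Stein}(\mathcal N\|\mathcal A)\ge\inf_\rho D_0(\rho)$, and the reverse inequality is immediate.

**Identification of $D_0$.** Take a limit point of minimisers for $D_\delta(\rho)$. Lower semicontinuity of $D$ gives $\min_{\mathcal A^\sharp}D(\rho\|\cdot)\le D_0(\rho)$.

Conversely, let $\omega_j\in(\mathcal A+\delta_jI)^\sharp$ converge to $\omega$, with $\delta_j\downarrow0$ and $D(\rho\|\omega)<\infty$. Let $P_j$ be the spectral projection of $\omega_j$ for its $\operatorname{rank}\omega$ largest eigenvalues, and put $\rho_j=P_j\rho P_j/\operatorname{tr}P_j\rho$. Then $\rho_j\to\rho$ and $D(\rho_j\|\omega_j)\to D(\rho\|\omega)$. For fixed $\delta$ and large $j$,
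$$D_\delta(\rho_j)\le D_{\delta_j}(\rho_j)\le D(\rho_j\|\omega_j).$$
So $D_\delta(\rho)\le D(\rho\|\omega)$ for all $\delta$, and $D_0(\rho)\le D(\rho\|\omega)$.

The minimum over $\mathcal N\times\mathcal A^\sharp$ is attained by joint lower semicontinuity. ∎

## 6. Proof of Theorem 3

If $C\le G(W)$ with $W=FF^*$, then
$$\operatorname{tr}TC^{\otimes n}\le\|T^{1/2}F(0)^{\otimes n}\|_2^2\le\int\operatorname{tr}TW^{\otimes n}.$$
Taking $W=\sigma+\delta I$ and letting $\delta\to0$ proves sufficiency.

For necessity, let $C\in\mathcal C(\mathcal R)$ and $\delta>0$. Put $\mathcal B=\mathcal R+\delta I$ and
$$\mathcal K=\{A\in\mathbb C^{d\times d}:AA^*\le\sigma\text{ for some }\sigma\in\mathcal B\}.$$
By (2), $C^{\otimes n}\le S_n(\mathcal B)$. We check the hypothesis of (P2) at the point $C^{1/2}$.

By Schur–Weyl duality, a permutation-invariant $Y$ has the form $\bigoplus_\lambda Y_\lambda\otimes I_{m_\lambda}$. Here $Y_\lambda$ has size $d_\lambda$, and $\sum d_\lambda^2\le(n+1)^{d^2}$. Cauchy–Schwarz and Schur orthogonality on $U(d)$ give
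$$\|Y\|_1^2\le\Big(\sum_\lambda d_\lambda^2\Big)\sum_\lambda\frac{m_\lambda^2\|Y_\lambda\|_2^2}{d_\lambda}\le(n+1)^{d^2}\int|\operatorname{tr}YU^{\otimes n}|^2\,dU.\tag{16}$$

A homogeneous polynomial of degree $n$ has the form $P(A)=\operatorname{tr}YA^{\otimes n}$ with such a $Y$. The function $\operatorname{tr}\sqrt{\cdot}$ is monotone and subadditive on positive matrices. Therefore
$$|P(C^{1/2})|\le\operatorname{tr}\sqrt{YC^{\otimes n}Y^*}\le\sqrt e\sum_{\sigma'}\|Y(\sigma'^{1/2})^{\otimes n}\|_1\le\operatorname{poly}(n)\max_{\mathcal K}|P|.$$
The sum is over the net of $\mathcal B$. The last step uses (16) and $\sigma'^{1/2}U\in\mathcal K$.

Since $\mathcal K$ is invariant under phases, the homogeneous parts of any polynomial $P$ are bounded on $\mathcal K$ by $\max_{\mathcal K}|P|$. So the estimate holds, with an extra factor $n+1$, for every $P$ of degree at most $n$. Applying it to powers of $P$ and taking roots gives $|P(C^{1/2})|\le\max_{\mathcal K}|P|$.

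Apply (P2) with $U=\{A:AA^*<\sigma+2\delta I\text{ for some }\sigma\in\mathcal R\}$. We obtain a disc $p$ centred at $C^{1/2}$, and a measurable $\sigma:\mathbb T\to\mathcal R$, with
$$pp^*\le W:=g\cdot(\sigma+2\delta I).$$
Here $g=1$ outside a set of measure at most $\eta$. On that set, $g$ is a constant $g_0\ge1$ independent of $\eta$.

By Lemma 5(a), applied to the discs $p(\cdot)x$, we have $C^{1/2}G(W)^{-1}C^{1/2}\le I$. For small $\eta$, it follows that
$$C\le G(W)\le g_0^{\eta}\,G(\sigma+2\delta I)\le G(\sigma+3\delta I).$$
Since $\delta$ is arbitrary, this proves necessity. The statement for invertible $\mathcal R$ follows from (1), compactness of $\mathcal R_1$ and closedness of $\mathcal C(\mathcal R)$. ∎

## 7. Proof of Theorem 4

By (2) and (4), uniformly in $t$,
$$Q(t)^n\le\operatorname{tr}S_n(\mathcal N)^{1-t}S_n(\mathcal A)^t\le p_n^6\,Q(t)^n.\tag{17}$$
In particular, $\log Q$ is continuous.

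For $A,B>0$ put $\operatorname{err}(A,B)=\min_T[\operatorname{tr}A(I-T)+\operatorname{tr}BT]$. The quantum Chernoff theorem for unnormalised operators [23, 24] states that
$$\operatorname{err}(A,B)\le\min_{0\le t\le1}\operatorname{tr}A^{1-t}B^t=\lim_{m\to\infty}\operatorname{err}(A^{\otimes m},B^{\otimes m})^{1/m}.\tag{18}$$

Sufficiency follows from (2), (17) and the inequality in (18), with $A=e^{nR_0}S_n(\mathcal N)$ and $B=e^{nR_1}S_n(\mathcal A)$.

For necessity, we may take the tests $T_n$ to be permutation invariant. Fix $k$ and let $n=km$. Let $\kappa$ be the size of the net defining $S_k(\mathcal A)$. By the method of types, the symmetrisation of a product of $n$ net points is at most $(n+1)^\kappa\bar\sigma^{\otimes n}$, where $\bar\sigma$ is their average. By convexity, $\bar\sigma\in\mathcal A$. Hence
$$\operatorname{tr}T_nS_k(\mathcal A)^{\otimes m}\le p_k^m(n+1)^\kappa\max_{\sigma\in\mathcal A}\operatorname{tr}T_n\sigma^{\otimes n}.$$
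The same argument applies to $I-T_n$ and $\mathcal N$.

With $A=e^{kR_0}S_k(\mathcal N)$ and $B=e^{kR_1}S_k(\mathcal A)$, we get $\operatorname{err}(A^{\otimes m},B^{\otimes m})\le p_k^me^{o(m)}$. By (17) and (18),
$$\min_t\big[(1-t)R_0+tR_1+\log Q(t)\big]\le\frac{\log p_k}{k}.$$
Let $k\to\infty$. ∎
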